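\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sphere}{\mathbb S^{d-1}}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\mathtt e}
\newcommand{\oce}{\mathtt o}
\newcommand{\vE}{\mathcal E}
\newcommand{\sM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

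\begin{document}

\title{Iterated sublinear expectations of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  A law invariant sublinear expectation, applied to a uniform random
  point of a convex body, produces a new convex body. Expected random
  polytopes, weighted-mean depth-trimmed regions, Ulam floating
  bodies, level sets of the Cram\'er transform and $L^p$-centroid
  bodies arise in this way. We prove that, for every spectral
  sublinear expectation other than the mean, and also for the entropic
  and higher moment ones, the rescaled iterates of this transform
  converge to an ellipsoid. This holds in every dimension and for
  every initial body. In particular, only ellipsoids are affinely
  equivalent to their transforms.

  For any law invariant sublinear expectation that differs from the
  mean and is continuous under bounded convergence, we show that a
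  body which has a hyperplane of symmetry and is homothetic to its
  transform is an ellipsoid, and that the iterates of unconditional
  bodies converge to ellipsoids. This applies to $L^p$-centroid bodies
  for all $p\in[1,\infty)$.
\end{abstract}

\section{Introduction}

Let $(\Omega,\mathfrak F,\P)$ be a non-atomic probability space. A real
functional $\ve$ of bounded random variables is a \emph{sublinear
  expectation} if it is monotone, positively homogeneous and
subadditive, and satisfies $\ve(\beta+a)=\ve(\beta)+a$ for constants
$a$. It is \emph{law invariant} if $\ve(\beta)$ depends only on the
distribution of $\beta$. The basic example is the average quantile
\begin{displaymath}
  \ve_\alpha(\beta)=\frac1\alpha\int_{1-\alpha}^1 q_\beta(t)\,dt,
  \quad \alpha\in(0,1],
\end{displaymath}
where $q_\beta$ is the quantile function of $\beta$. The mixtures
\begin{equation}
  \label{eq:spectral}
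  \ve(\beta)=\int_{(0,1]}\ve_\alpha(\beta)\,\nu(d\alpha)
\end{equation}
over probability measures $\nu$ are called \emph{spectral}. Under a
continuity assumption, these are the law invariant sublinear
expectations that are additive on comonotonic variables, and all other
law invariant ones are their suprema, see \cite{kus01}.

If $\eta$ is a bounded random vector, then $\ve(\langle\eta,u\rangle)$
is sublinear in $u$. It is therefore the support function of a compact
convex set $\vE(\eta)$, that is,
\begin{equation}
  \label{eq:def}
  h(\vE(\eta),u)=\ve(\langle\eta,u\rangle).
\end{equation}
This set is the value at $\{\eta\}$ of an exact set-valued sublinear
expectation in the sense of Molchanov and M\"uhlemann
\cite[Sec.~5.2]{mm21}, who interpret it as a depth-trimmed region of
$\eta$. If $\xi$ is uniformly distributed in a convex body
$K\subset\R^d$, we write $\vE(K)$ for $\vE(\xi)$. The \emph{sublinear
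  transform} $K\mapsto\vE(K)$ was studied by Molchanov and Turin
\cite{mt21}, who showed that it includes several classical
constructions of convex geometry.

The transform commutes with invertible affine maps, and so takes each
ellipsoid to a homothetic copy of itself. Whether other bodies have
this property is left open in \cite{mt21}. Behind this question lies a
stronger one: what shape emerges if the transform is applied
repeatedly to an arbitrary convex body?

With quantiles in place of sublinear expectations, the first question
is the homothety conjecture of Sch\"utt and Werner \cite{sw94} on
floating bodies. It is false in the plane \cite{anrsy25}, and it has
been confirmed for centrally symmetric planar bodies and centrally
symmetric bodies of revolution \cite{sta26}; see \cite{zaw25} for
related planar problems. For $L^p$-centroid bodies, Reuter
\cite{reu23} proved that there are no non-ellipsoidal solutions near
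the ball. As recalled there, the planar case with $p=1$ is due to
Petty. Global classifications are known for the intersection body
operator \cite{msy24} and for the composition of the $L^p$-centroid
and polar $L^p$-projection operators \cite{dw26,lx26}. Those equations
describe critical points of affine isoperimetric problems, whereas no
variational description of the equation $\vE(K)=cK$ seems to be
available. We are not aware of earlier results on the global behaviour
of iterated sublinear transforms. The closest analogue is the theorem
of Andrews \cite{and96} on the convergence of the affine normal flow,
which formally corresponds to iterating with $\ve_\alpha$ as
$\alpha\downarrow0$.

This paper answers both questions for a class of expectations that
contains all spectral ones except the mean, as well as the entropic
and higher moment ones. For them, the rescaled iterates of every
convex body converge to an ellipsoid (Theorem~\ref{thr:main}).
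Consequently, a body that is affinely equivalent to one of its
iterates is an ellipsoid. No smoothness, symmetry or closeness to the
ball is assumed.

For a general law invariant expectation with the same continuity
property, we answer the first question for bodies with a hyperplane of
symmetry (Theorem~\ref{thr:mirror}), and the second one for bodies
with $d$ independent reflections. The case of a general expectation
and a body without reflections remains open.

Section~\ref{sec:transforms} specifies the expectations under
consideration. The main construction appears in
Section~\ref{sec:lifts}. We append to $\xi$ a coordinate
$f(\xi)\cos\vartheta$, where $\vartheta$ is an independent uniform
angle. The sublinear expectation of this vector defines a monotone
operator, which takes functions on $K$ to functions on $\vE(K)$. The
power of a point with respect to a ball can be extended to convex
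bodies in two ways, using either chords or enclosing balls. The first
extension turns out to be a supersolution for this operator, and a
strict one unless $K$ is an ellipsoid. The second is a subsolution.
Section~\ref{sec:iterations} compares the two and obtains a functional
that decreases along the iterations. Section~\ref{sec:applications}
spells out the results for particular transforms.

Several ingredients have precedents. The bound for chords is a version
of the parallel chord argument of Campi and Gronchi \cite{cg02}, which
is extended to law invariant norms in \cite{gar26}. The bound for
enclosing balls rests on a variance inequality of Brascamp--Lieb type,
compare \cite{ngu14}. We derive it from Pr\'ekopa's theorem by a second
order expansion, in the manner of \cite{bl00}. The comparison of the
two bounds was suggested by Brickell's proof of Deicke's theorem
\cite{bri65} and by the use of inscribed and enclosing balls in
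curvature flows \cite{and12}.

Throughout, $d\geq2$, and $K,L$ are convex bodies in $\R^d$, that is,
compact convex sets with interior points. The inradius of $K$ is
$r(K)$, and $B(a,R)$ is the ball with centre $a$ and radius $R$. The
vector $\xi$ is uniform in $K$, and $\vartheta$ is uniform on
$[0,2\pi)$ and independent of $\xi$. Integrals in $dv$ are taken with
respect to the uniform probability measure on $\Sphere$. Convergence
of sets refers to the Hausdorff metric.

\section{Sublinear transforms}
\label{sec:transforms}

\subsection{Regular expectations}

The mean and the essential supremum yield trivial transforms, namely
the centroid of $K$ and $K$ itself. The following definition excludes
both.

\begin{definition}
  A law invariant sublinear expectation $\ve$ is \emph{regular} if it
  differs from the mean, and $\ve(\beta_n)\to\ve(\beta)$ whenever
  $\beta_n$ are uniformly bounded and $\beta_n\to\beta$ a.s.
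\end{definition}

The continuity requirement holds for spectral expectations by
dominated convergence. It also holds for sublinear expectations that
are finite on $L^p$ for some $p<\infty$, as in \cite{mm21}. From now
on, $\ve$ is regular. By \cite{jst06} and \cite[Sec.~4.5]{fs04},
\begin{equation}
  \label{eq:dual}
  \ve(\beta)=\max_{\gamma\in\sM}\E(\gamma\beta),
\end{equation}
where $\sM\neq\{1\}$ is a convex, $L^1$-closed and uniformly
integrable family of nonnegative random variables with mean one.
Together with each $\gamma$, it contains all random variables
distributed as $\gamma$. Thus,
\begin{displaymath}
  \vE(\eta)=\{\E(\gamma\eta):\;\gamma\in\sM\},
\end{displaymath}
and this set depends only on the distribution of $\eta$.

Uniform integrability yields that
\begin{equation}
  \label{eq:omega}
  \omega(t)=\sup\big\{\E(\gamma|\chi|):\;\gamma\in\sM,\;
  |\chi|\leq1,\; \E|\chi|\leq t\big\}\to0\quad\text{as }t\downarrow0.
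\end{equation}
If uniformly bounded vectors $\eta_n$ converge to $\eta$ in
distribution, then $\vE(\eta_n)\to\vE(\eta)$. Indeed, the quantile
coupling of $\langle\eta_n,u\rangle$ and $\langle\eta,u\rangle$ shows
that the support functions converge pointwise.

\begin{lemma}
  \label{lemma:optimal}
  If $\beta$ has a continuous distribution and $\gamma$ attains the
  maximum in \eqref{eq:dual}, then $\gamma=\psi(\beta)$ a.s.\ for a
  nondecreasing function $\psi$.
\end{lemma}
\begin{proof}
  Let $F$ be the distribution function of $\beta$. Then
  $\gamma'=q_\gamma(F(\beta))$ is distributed as $\gamma$, and so
  belongs to $\sM$. We have
  $\E(\gamma\beta)=\int_0^\infty\E(\beta\one_{\{\gamma>a\}})\,da$, and
  likewise for $\gamma'$. Among events $A$ of a given probability,
  $\E(\beta\one_A)$ is maximised only by an upper level set of
  $\beta$. Since $\E(\gamma\beta)\geq\E(\gamma'\beta)$, the events
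  $\{\gamma>a\}$ and $\{\gamma'>a\}$ a.s.\ coincide for almost all
  $a$. Hence $\gamma=\gamma'$.
\end{proof}

For $u\in\Sphere$, the density $g_u$ of $\langle\xi,u\rangle$ is
unimodal by the Brunn--Minkowski inequality. The body $K$ contains two
cones based on any section orthogonal to $u$, with heights adding up
to the width of $K$ in direction $u$. This width is at least $2r(K)$,
whence
\begin{equation}
  \label{eq:density}
  g_u\leq \frac{d}{2r(K)}.
\end{equation}

\begin{lemma}
  \label{lemma:inradius}
  There is a $c_0>0$, depending only on $\ve$ and $d$, such that
  $\vE(K)$ is a convex body with $r(\vE(K))\geq c_0r(K)$ for all $K$.
\end{lemma}
\begin{proof}
  Fix a nonconstant $\gamma\in\sM$, let $U$ be uniform on $(0,1)$, and
  let $\beta=\langle\xi,u\rangle$ with $u\in\Sphere$. By
  \eqref{eq:density}, the function $q_\beta(t)-2r(K)t/d$ is
  nondecreasing. Therefore,
  \begin{displaymath}
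    \ve(\beta)-\E\beta\geq\Cov(q_\gamma(U),q_\beta(U))
    \geq \frac2d\Cov(q_\gamma(U),U)\,r(K)=:c_0r(K),
  \end{displaymath}
  and $c_0>0$. Thus $\vE(K)\supset B(\E\xi,c_0r(K))$.
\end{proof}

In particular, the iterates $\vE^n(K)$, $n\geq0$, are well defined.

\subsection{Admissible expectations}

Let $\Phi$ be the family of convex functions $\varphi:\R\to\R$ such
that $\varphi(t)-t\to\infty$ as $|t|\to\infty$, and such that the
distributional derivative $\varphi''$ is either a log-concave function
or a multiple of a point mass. For $\varphi\in\Phi$, put
\begin{equation}
  \label{eq:oce}
  \oce_\varphi(\beta)=\min_{t\in\R}\big(t+\E\varphi(\beta-t)\big).
\end{equation}
Functionals of this form are known as optimised certainty equivalents,
see \cite{bt07}.

\begin{definition}
  A regular sublinear expectation is \emph{admissible} if it is a
  mixture of functionals of the form
  $\inf_{\varphi\in\Phi'}\oce_\varphi$ with $\Phi'\subset\Phi$.
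\end{definition}

\begin{example}[Spectral expectations]
  \label{ex:spectral}
  For $\alpha\in(0,1)$, we have $\ve_\alpha=\oce_\varphi$ with
  $\varphi(t)=t_+/\alpha$, and $\ve_1=\inf_{\alpha<1}\ve_\alpha$. Thus
  \eqref{eq:spectral} is admissible unless $\nu$ is concentrated at
  $1$.
\end{example}

\begin{example}[Entropic expectation]
  \label{ex:entropic}
  For $a>0$, the entropic value-at-risk
  \begin{displaymath}
    \ve(\beta)=\inf_{\lambda>0}\lambda\big(a+\log\E e^{\beta/\lambda}\big)
  \end{displaymath}
  is represented by the uniformly integrable family of densities with
  $\E(\gamma\log\gamma)\leq a$, see \cite{ahm12}. It is admissible,
  being the infimum of $\oce_\varphi$ over
  $\varphi(t)=\lambda(e^{t/\lambda}-1+a)$, $\lambda>0$.
\end{example}

\begin{example}[Higher moment expectations]
  For $a>1$ and $p\in[2,\infty)$, the sublinear expectation
  $\ve(\beta)=\inf_t(t+a\|(\beta-t)_+\|_p)$ from \cite{kro07} is
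  admissible. Here one takes
  $\varphi(t)=\lambda(1-1/p)+\lambda^{1-p}a^pt_+^p/p$, $\lambda>0$.
\end{example}

\section{Lifts}
\label{sec:lifts}

\subsection{Definition}

For a bounded Borel function $f:K\to[0,\infty)$, consider the random
vector
\begin{displaymath}
  \eta_f=(\xi,f(\xi)\cos\vartheta)
\end{displaymath}
in $\R^{d+1}$. The set $\vE(\eta_f)$ projects onto $\vE(K)$ and is
symmetric in the last coordinate. Therefore,
\begin{equation}
  \label{eq:lift}
  \vE(\eta_f)=\big\{(x,z):\; x\in\vE(K),\;|z|\leq T_Kf(x)\big\}
\end{equation}
for a nonnegative concave function $T_Kf$ on $\vE(K)$. For
$\gamma\in\sM$, define the function $k_\gamma$ by
$k_\gamma(\xi)=\E(\gamma\cos\vartheta\,|\,\xi)$.

\begin{lemma}
  \label{lemma:monotone}
  For each $x\in\vE(K)$,
  \begin{equation}
    \label{eq:kernel}
    T_Kf(x)=\max\big\{\E\big(|k_\gamma(\xi)|f(\xi)\big):\;
    \gamma\in\sM,\;\E(\gamma\xi)=x\big\}.
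  \end{equation}
  In particular, $T_K$ is monotone, positively homogeneous and
  subadditive.
\end{lemma}
\begin{proof}
  Without the absolute value, \eqref{eq:kernel} is the definition of
  $T_Kf$. Given $\gamma$, rotate $\vartheta$ by $\pi$ on the event
  $\{k_\gamma(\xi)<0\}$. This does not alter the distribution of
  $(\xi,\vartheta)$, and so the point
  $(\E(\gamma\xi),\E(|k_\gamma(\xi)|f(\xi)))$ belongs to
  $\vE(\eta_f)$.
\end{proof}

\subsection{Chord functions}

For $y\in K$ and $v\in\Sphere$, let
$l_K(y,v)=\max\{t\geq0:\;y+tv\in K\}$, and define
\begin{displaymath}
  \rho_{K,v}(y)=\sqrt{l_K(y,v)\,l_K(y,-v)},\qquad
  \rho_K(y)=\exp\int\log\rho_{K,v}(y)\,dv.
\end{displaymath}
These functions increase with $K$. They are jointly continuous in all
their arguments as long as $y\in\Int K$. If $K=B(a,R)$, then both equal
$\sqrt{R^2-\|y-a\|^2}$ by the intersecting chords theorem.

Let $\delta=\dist(y,\partial K)$, and let $u$ be the unit normal of a
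supporting hyperplane at distance $\delta$ from $y$. Both numbers
$l_K(y,\pm v)$ lie between $\delta$ and $\diam K$, and one of them is
at most $\delta/|\langle u,v\rangle|$. Since
$\log|\langle u,v\rangle|$ is integrable in $v$,
\begin{equation}
  \label{eq:rho-bounds}
  \dist(y,\partial K)\leq\rho_K(y)
  \leq C_d\sqrt{\dist(y,\partial K)\diam K}
\end{equation}
with a constant $C_d$ depending only on $d$.

\begin{proposition}
  \label{prop:chord}
  For all $K$ and $v\in\Sphere$, we have
  $T_K\rho_{K,v}\leq\rho_{\vE(K),v}$. Equality holds if $K$ is
  invariant under the orthogonal reflection in a hyperplane with
  normal $v$.
\end{proposition}
\begin{proof}
  Identify $\R^d$ with $v^\perp\times\R$. Let $m(y')$ and $\ell(y')$
  be the midpoint and the half-length of the chord of $K$ over
  $y'\in v^\perp$. Then $\xi=(\xi',m(\xi')+\ell(\xi')U)$, where $U$ is
  uniform on $[-1,1]$ and independent of $\xi'$. With $f=\rho_{K,v}$,
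  we have $f(\xi)=\ell(\xi')\sqrt{1-U^2}$. As a vector in
  $v^\perp\times\R^2$,
  \begin{displaymath}
    \eta_f=\big(\xi',\,(m(\xi'),0)+\ell(\xi')Z\big),\qquad
    Z=\big(U,\sqrt{1-U^2}\cos\vartheta\big).
  \end{displaymath}
  By the theorem of Archimedes, $Z$ is the planar projection of a
  uniform point on $\mathbb S^2$. Hence the distribution of $\eta_f$
  does not change if $Z$ is replaced by $OZ$ for a rotation $O$ of the
  plane.

  Let $(x',t,z)=\E(\gamma\eta_f)$ with $\gamma\in\sM$. Put
  $\mu=\E(\gamma m(\xi'))$ and $b=\E(\gamma\ell(\xi')Z)$, so that
  $b=(t-\mu,z)$. The set $\vE(\eta_f)$ contains $(x',(\mu,0)+Ob)$ for
  all $O$. In particular, $\vE(K)$ contains the two points
  $(x',\mu\pm\|b\|)$. Therefore,
  \begin{displaymath}
    z^2=(\mu+\|b\|-t)(t-\mu+\|b\|)\leq\rho_{\vE(K),v}(x',t)^2,
  \end{displaymath}
  which is the claimed inequality.

  In the symmetric case, assume that $m=0$. The section of
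  $\vE(\eta_f)$ over $x'$ is then convex and rotation invariant, and
  so is a disc. Its projection on the first axis is the chord of
  $\vE(K)$ over $x'$. This yields the equality.
\end{proof}

Averaging over directions makes the inequality strict.

\begin{theorem}
  \label{thr:strict}
  For all $K$, we have $T_K\rho_K\leq\rho_{\vE(K)}$. If equality holds
  at some interior point of $\vE(K)$, then $K$ is an ellipsoid.
\end{theorem}
\begin{proof}
  \textsl{Inequality.} Let $x\in\vE(K)$ be such that
  $T_K\rho_K(x)>0$. Choose $\gamma\in\sM$ with
  $\E(\gamma\eta_{\rho_K})=(x,T_K\rho_K(x))$, and put
  \begin{displaymath}
    a_v=\E\big(|k_\gamma(\xi)|\rho_{K,v}(\xi)\big),\qquad
    A=\exp\int\log a_v\,dv.
  \end{displaymath}
  The function $v\mapsto a_v$ is positive and continuous. By
  Lemma~\ref{lemma:monotone} and Proposition~\ref{prop:chord},
  $a_v\leq\rho_{\vE(K),v}(x)$, whence $A\leq\rho_{\vE(K)}(x)$. The
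  inequality between the geometric and arithmetic means gives
  \begin{equation}
    \label{eq:amgm}
    \frac{\rho_K(y)}{A}\leq\int\frac{\rho_{K,v}(y)}{a_v}\,dv,
    \quad y\in\Int K.
  \end{equation}
  Substitute $y=\xi$, multiply by $|k_\gamma(\xi)|$ and take
  expectations to obtain $T_K\rho_K(x)\leq A$.

  \smallskip
  \noindent
  \textsl{Equality.} Assume that $x\in\Int\vE(K)$ and
  $T_K\rho_K(x)=\rho_{\vE(K)}(x)$. This value is positive, so the
  above argument applies. It shows that \eqref{eq:amgm} is an equality
  for almost all $y$ with $k_\gamma(y)\neq0$. We first check that such
  $y$ fill an open set.

  Since $x$ is an interior point, $\vE(\eta_{\rho_K})$ has an outer
  normal of the form $(u,1)$ at $(x,T_K\rho_K(x))$. Thus $\gamma$
  attains the maximum in \eqref{eq:dual} for
  $\beta=\langle\xi,u\rangle+\rho_K(\xi)\cos\vartheta$. This variable
  has a continuous distribution and a.s.\ belongs to the open interval
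  \begin{displaymath}
    J=\big\{\langle y,u\rangle+s\rho_K(y):\; y\in\Int K,\;|s|<1\big\}.
  \end{displaymath}
  By Lemma~\ref{lemma:optimal}, $\gamma=\psi(\beta)$ with $\psi$
  nondecreasing on $J$. As $T_K\rho_K(x)>0$, the function $\psi$ is
  not constant. Hence there is a $t_0\in J$ such that
  $\psi(t)<\psi(t')$ for all $t<t_0<t'$ in $J$. The set
  \begin{displaymath}
    G=\big\{y\in\Int K:\;|\langle y,u\rangle-t_0|<\rho_K(y)\big\}
  \end{displaymath}
  is open and non-empty. For almost all $y\in G$,
  \begin{displaymath}
    k_\gamma(y)=\frac1\pi\int_0^{\pi/2}
    \Big[\psi\big(\langle y,u\rangle+\rho_K(y)\cos s\big)
    -\psi\big(\langle y,u\rangle-\rho_K(y)\cos s\big)\Big]\cos s\,ds>0.
  \end{displaymath}

  By continuity, the equality in \eqref{eq:amgm} now implies that
  $\rho_{K,v}(y)/a_v=\rho_K(y)/A$ for all $y\in G$ and all
  $v\in\Sphere$. Let $Q=\rho_K^2/A^2$, and let $G_0\subset G$ be an
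  open cube. Whenever $y$ and $y+tv$ belong to $G_0$,
  \begin{equation}
    \label{eq:quadric}
    Q(y+tv)=a_v^{-2}\big(l_K(y,v)-t\big)\big(l_K(y,-v)+t\big).
  \end{equation}
  In particular, $Q$ is quadratic in each coordinate on $G_0$. By
  Lagrange interpolation, it coincides there with a polynomial $P$.
  Fix $y\in G_0$. Then \eqref{eq:quadric}, with $P$ in place of $Q$,
  holds for all $t\in\R$ and $v\in\Sphere$. Thus $P$ has degree two,
  its quadratic part is negative definite, and $K=\{P\geq0\}$.
\end{proof}

\subsection{Constant functions}

The function $\rho_K$ vanishes on $\partial K$, so that a bounded
function need not be dominated by a multiple of it. The next estimate
deals with this without any smoothness assumption.

\begin{lemma}
  \label{lemma:constant}
  There is a $\kappa\geq1$, depending only on $\ve$ and $d$, such that
  for all $K$,
  \begin{equation}
    \label{eq:constant}
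    r(K)\,T_K1\leq\frac{\kappa}{4}\,\rho_{\vE(K)}+\frac14\,r(\vE(K)).
  \end{equation}
\end{lemma}
\begin{proof}
  Let $x\in\vE(K)$ and $\delta=\dist(x,\partial\vE(K))$. Choose
  $u\in\Sphere$ such that $\beta=\langle\xi,u\rangle$ satisfies
  $\ve(\beta)=\langle x,u\rangle+\delta$. For $\zeta>0$, let
  $\beta'=\beta+\zeta\cos\vartheta$, and let $\gamma$ attain the
  maximum in \eqref{eq:dual} for $\beta'$. By
  Lemma~\ref{lemma:optimal}, $\gamma$ is a function of $\beta'$. With
  $\chi=\E(\cos\vartheta\,|\,\beta')$, we obtain
  \begin{displaymath}
    \langle x,u\rangle+\zeta\,T_K1(x)\leq\ve(\beta')=\E(\gamma\beta')
    \leq\ve(\beta)+\zeta\,\E(\gamma\chi).
  \end{displaymath}
  The density $g_u$ is unimodal, so its total variation is at most
  $d/r(K)$ by \eqref{eq:density}. Since $\E\cos\vartheta=0$,
  \begin{displaymath}
    \E|\chi|=\int_\R\Big|\E\Big(\cos\vartheta\,
    \big(g_u(t-\zeta\cos\vartheta)-g_u(t)\big)\Big)\Big|\,dt
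    \leq\frac{\zeta d}{r(K)}.
  \end{displaymath}
  Letting $\zeta=\eps r(K)$ yields
  \begin{displaymath}
    r(K)\,T_K1(x)\leq\delta/\eps+\omega(\eps d)\,r(K).
  \end{displaymath}
  Use \eqref{eq:omega} to choose $\eps\in(0,1)$ with
  $\omega(\eps d)\leq c_0/4$. Then \eqref{eq:constant} with
  $\kappa=4/\eps$ follows from \eqref{eq:rho-bounds} and
  Lemma~\ref{lemma:inradius}.
\end{proof}

\subsection{Enclosing balls}

Define
\begin{displaymath}
  \sigma_K(y)=\inf\big\{\sqrt{R^2-\|y-a\|^2}:\;K\subset B(a,R)\big\},
  \quad y\in K.
\end{displaymath}
Since the chord functions increase with $K$, we have
$\rho_{K,v}\leq\sigma_K$ for all $v$. The function
$\sigma_K(y)^2+\|y\|^2$ is an infimum of affine functions, and so is
concave.

We use Pr\'ekopa's theorem \cite{pre73}: integrating a log-concave
function over some of its variables gives a log-concave function of
the remaining ones. For $u\in B(0,1)$, write
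$\hat u=(u,\sqrt{1-\|u\|^2})$.

\begin{lemma}
  \label{lemma:concave}
  Let $f=\sigma_K$ and $\varphi\in\Phi$. Then
  $H(u)=\oce_\varphi(\langle\eta_f,\hat u\rangle)$ is concave on
  $B(0,1)$.
\end{lemma}
\begin{proof}
  The convolutions of $\varphi$ with centred Gaussian densities belong
  to $\Phi$ and dominate $\varphi$. They converge to $\varphi$ locally
  uniformly as the variance tends to zero. Thus $\oce_\varphi$ is the
  infimum of the corresponding functionals, and we may assume that
  $\varphi$ is smooth and $\varphi''$ is positive and log-concave.

  The function $H$ is continuous, since
  $\oce_\varphi(\langle\eta_f,\cdot\rangle)$ is finite and convex on
  $\R^{d+1}$. It therefore suffices to show that, for $\|u\|<1$ and
  $w\neq0$,
  \begin{equation}
    \label{eq:schwarz}
    \limsup_{s\to0}s^{-2}\big(H(u+sw)+H(u-sw)-2H(u)\big)\leq0.
  \end{equation}
  Put $n(s)=\widehat{u+sw}$ and $\zeta=\sqrt{1-\|u\|^2}$, and scale
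  $w$ so that $\|n'(0)\|=1$. The first $d$ coordinates of $n''$
  vanish. Differentiating $\|n(s)\|^2=1$ twice gives
  $n''(0)=(0,-1/\zeta)$.

  Let $t$ attain the minimum in \eqref{eq:oce} for
  $\beta=\langle\eta_f,\hat u\rangle$. For any $\tau\in\R$, the smooth
  function
  \begin{displaymath}
    F(s)=t+s\tau+\E\varphi\big(\langle\eta_f,n(s)\rangle-t-s\tau\big)
  \end{displaymath}
  dominates $H(u+sw)$, with equality at $s=0$. So \eqref{eq:schwarz}
  follows if $F''(0)\leq0$ for some $\tau$. On $K\times\R$, define
  \begin{displaymath}
    V(y,z)=f(y)^2-z^2,\qquad
    \ell(y,z)=\langle(y,z),n'(0)\rangle-\tau.
  \end{displaymath}
  Integration by parts in $\vartheta$ shows that
  \begin{displaymath}
    \E\big(\varphi'(\beta-t)f(\xi)\cos\vartheta\big)
    =\zeta\,\E\big(\varphi''(\beta-t)f(\xi)^2\sin^2\vartheta\big).
  \end{displaymath}
  Since $V(\eta_f)=f(\xi)^2\sin^2\vartheta$, it follows that
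  \begin{displaymath}
    F''(0)=\E\Big(\varphi''(\beta-t)\big(\ell(\eta_f)^2-V(\eta_f)\big)\Big).
  \end{displaymath}
  As $f>0$ on $\Int K$, the vector $\eta_f$ has a density proportional
  to $V^{-1/2}$ on $\{V>0\}$. Let $\mu$ be the measure on $K\times\R$
  with the log-concave density
  $\varphi''(\langle(y,z),\hat u\rangle-t)$. It remains to find $\tau$
  such that
  \begin{equation}
    \label{eq:variance}
    \int_{\{V>0\}}V^{-1/2}\ell^2\,d\mu\leq\int V_+^{1/2}\,d\mu.
  \end{equation}

  Choose $\tau$ so that $\int V_+^{1/2}\ell\,d\mu=0$. The function
  $V+\|(y,z)\|^2=f(y)^2+\|y\|^2$ is concave, and $\|(y,z)\|^2-\ell^2$
  is convex because $\|n'(0)\|=1$. Thus $V+\ell^2$ is concave, and
  \begin{displaymath}
    V_s=V+2s\ell-s^2=(V+\ell^2)-(\ell-s)^2
  \end{displaymath}
  is jointly concave in $(y,z,s)$. The sets $\{V_s>0\}$ are uniformly
  bounded for bounded $s$. By Pr\'ekopa's theorem,
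  $I(s)=\int(V_s)_+^{3/2}\,d\mu$ is log-concave. Furthermore, $I(0)>0$
  and $I'(0)=3\int V_+^{1/2}\ell\,d\mu=0$, whence $I(s)\leq I(0)$ for
  all $s$. By convexity, the remainder
  \begin{displaymath}
    \Delta_s=(V_s)_+^{3/2}-V_+^{3/2}-\tfrac32V_+^{1/2}(2s\ell-s^2)
  \end{displaymath}
  is nonnegative, and
  \begin{displaymath}
    \int\Delta_s\,d\mu=I(s)-I(0)+\tfrac32s^2\int V_+^{1/2}\,d\mu
    \leq\tfrac32s^2\int V_+^{1/2}\,d\mu.
  \end{displaymath}
  On $\{V>0\}$, we have $s^{-2}\Delta_s\to\frac32V^{-1/2}\ell^2$ as
  $s\to0$. Fatou's lemma yields \eqref{eq:variance}.
\end{proof}

\begin{theorem}
  \label{thr:outer}
  If $\ve$ is admissible, then $T_K\sigma_K\geq\sigma_{\vE(K)}$ for
  all $K$.
\end{theorem}
\begin{proof}
  Let $C=\vE(\eta_{\sigma_K})$. Concavity is preserved by infima and
  mixtures. By Lemma~\ref{lemma:concave}, the function
  \begin{equation}
    \label{eq:H}
    u\mapsto h(C,\hat u)=\ve(\langle\eta_{\sigma_K},\hat u\rangle)
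  \end{equation}
  is concave on $B(0,1)$. Fix $u$ with $\|u\|<1$. There are
  $a\in\R^d$ and $R\in\R$ such that
  $h(C,\hat w)\leq R+\langle a,w\rangle$ for all $w\in B(0,1)$, with
  equality at $w=u$. For $w\in\Sphere$, the left-hand side is
  $h(\vE(K),w)$. Hence $\vE(K)\subset B(a,R)$.

  Let $x\in\vE(K)$ and $z=\sigma_{\vE(K)}(x)$. Then
  $\|(x-a,z)\|\leq R$, and so
  \begin{displaymath}
    \langle(x,z),\hat u\rangle\leq\langle a,u\rangle+R=h(C,\hat u).
  \end{displaymath}
  By continuity, $\langle(x,z),\hat u\rangle\leq h(C,\hat u)$ for all
  $u\in B(0,1)$. Since $z\geq0$ and $C$ is symmetric in the last
  coordinate, the same bound holds for unit vectors with a negative
  last coordinate. Therefore, $(x,z)\in C$.
\end{proof}

\section{Iterations and fixed shapes}
\label{sec:iterations}

\subsection{A contraction property}

Let $\kappa$ be the constant from Lemma~\ref{lemma:constant}. For a
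bounded function $f:K\to[0,\infty)$, put
\begin{displaymath}
  N_K(f)=\inf\big\{a+\kappa b:\;a,b\geq0,\;
  f\leq a\rho_K+b\,r(K)\text{ on }K\big\}.
\end{displaymath}
This functional is finite, monotone and sublinear in $f$. It does not
change if a homothety is applied to $K$ together with the graph of
$f$. Since $r(K)\leq\sup\rho_K$ and $\kappa\geq1$,
\begin{equation}
  \label{eq:sup}
  \sup f\leq N_K(f)\sup\rho_K.
\end{equation}
The strictness in Theorem~\ref{thr:strict} is measured by
\begin{displaymath}
  D(K)=\inf\Big\{1-\frac{T_K\rho_K(x)}{\rho_{\vE(K)}(x)}:\;
  x\in\vE(K),\;\rho_{\vE(K)}(x)\geq\frac{r(\vE(K))}{2\kappa}\Big\}.
\end{displaymath}
The infimum is taken over a non-empty set by \eqref{eq:rho-bounds}.
The number $D(K)$ belongs to $[0,1]$ and is invariant under
homotheties.

\begin{lemma}
  \label{lemma:contraction}
  For each bounded Borel function $f:K\to[0,\infty)$,
  \begin{equation}
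    \label{eq:contraction}
    N_{\vE(K)}(T_Kf)\leq\big(1-\tfrac12D(K)\big)N_K(f).
  \end{equation}
\end{lemma}
\begin{proof}
  Write $L=\vE(K)$ and $D=D(K)$. We have
  \begin{displaymath}
    T_K\rho_K\leq(1-D)\rho_L+\frac{D}{2\kappa}\,r(L)\quad\text{on }L.
  \end{displaymath}
  Indeed, this follows from the definition of $D$ where
  $\rho_L\geq r(L)/(2\kappa)$, and from Theorem~\ref{thr:strict}
  elsewhere. Hence $N_L(T_K\rho_K)\leq1-D/2$. By
  Lemma~\ref{lemma:constant},
  $N_L(r(K)T_K1)\leq\kappa/2\leq(1-D/2)\kappa$. If
  $f\leq a\rho_K+b\,r(K)$, then Lemma~\ref{lemma:monotone} gives
  $N_L(T_Kf)\leq(1-D/2)(a+\kappa b)$.
\end{proof}

\begin{lemma}
  \label{lemma:limit}
  If $L_n$ converges to a convex body $L$ and $D(L_n)\to0$, then $L$
  is an ellipsoid. In particular, $D(L)=0$ only if $L$ is an
  ellipsoid.
\end{lemma}
\begin{proof}
  We have $\vE(L_n)\to\vE(L)$. Choose $x_n\in\vE(L_n)$ such that
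  \begin{displaymath}
    \rho_{\vE(L_n)}(x_n)\geq\frac{r(\vE(L_n))}{2\kappa},\qquad
    \frac{T_{L_n}\rho_{L_n}(x_n)}{\rho_{\vE(L_n)}(x_n)}\to1.
  \end{displaymath}
  By \eqref{eq:rho-bounds}, the distances from $x_n$ to
  $\partial\vE(L_n)$ are bounded away from zero. Passing to a
  subsequence, assume that $x_n\to x\in\Int\vE(L)$. Then
  \begin{displaymath}
    \big(x_n,T_{L_n}\rho_{L_n}(x_n)\big)\to\big(x,\rho_{\vE(L)}(x)\big).
  \end{displaymath}
  Since $\rho_{L_n}\to\rho_L$ on $\Int L$, the uniformly bounded
  vectors $\eta_{\rho_{L_n}}$ built from $L_n$ converge in
  distribution to the vector $\eta_{\rho_L}$ built from $L$. Their
  sublinear expectations converge too, so the limit point above
  belongs to $\vE(\eta_{\rho_L})$. Thus
  $T_L\rho_L(x)\geq\rho_{\vE(L)}(x)$, and Theorem~\ref{thr:strict}
  applies.
\end{proof}

\subsection{Convergence to ellipsoids}

A \emph{reflection} is an affine involution of $\R^d$ whose fixed
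points form a hyperplane. Its \emph{direction} is an eigenvector of
its linear part with eigenvalue $-1$. If the covariance matrix of
$\xi$ is the identity, which can be arranged by a linear map, then all
reflections that preserve $K$ are orthogonal. By affine equivariance,
they also preserve the iterates of $K$.

Denote by $K^*$ the homothetic copy of $K$ with centroid at the origin
and inradius one.

\begin{theorem}
  \label{thr:main}
  Let $\ve$ be a regular sublinear expectation, and let $K$ be a
  convex body in $\R^d$. Assume that at least one of the following
  conditions holds:
  \begin{enumerate}[i)]
  \item $\ve$ is admissible;
  \item $K$ is invariant under $d$ reflections with linearly
    independent directions.
  \end{enumerate}
  Then $(\vE^n(K))^*$ converges to an ellipsoid as $n\to\infty$.
\end{theorem}
\begin{proof}
  The assumptions and the conclusion are invariant under invertible
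  affine maps. In case ii), choose a position in which the reflections
  are orthogonal. Write $K_n=\vE^n(K)$, and let $L$ denote a homothetic
  copy of one of these bodies.

  In case i), put $S=\Sphere$ and $f_L=\sigma_L$. In case ii), let
  $S$ consist of the unit directions of the reflections, and put
  $f_L=\max_{v\in S}\rho_{L,v}$. In both cases,
  \begin{displaymath}
    f_L\leq\sigma_L\qquad\text{and}\qquad T_Lf_L\geq f_{\vE(L)}.
  \end{displaymath}
  The second inequality is Theorem~\ref{thr:outer} in case i). In case
  ii), it follows from the equality in Proposition~\ref{prop:chord}
  and the monotonicity of $T_L$. By Lemma~\ref{lemma:contraction}, the
  numbers $N_n=N_{K_n}(f_{K_n})$ satisfy
  \begin{equation}
    \label{eq:decrease}
    N_{n+1}\leq\big(1-\tfrac12D(K_n)\big)N_n.
  \end{equation}

  \smallskip
  \noindent
  \textsl{Limit points.} Let $W(L)$ be the largest width of $L$ in
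  directions from $S$. Since $S$ spans $\R^d$, we have
  $W(L)\geq c\diam L$ with $c>0$ depending only on $S$. The body $L$
  has a chord of length $W(L)$ with direction in $S$. In case i) this
  is a diameter, and in case ii) it joins a support point to its
  mirror image. At the midpoint of this chord, $f_L\geq W(L)/2$.
  Applying \eqref{eq:sup} and \eqref{eq:rho-bounds} to $L=K_n^*$, we
  obtain
  \begin{equation}
    \label{eq:width}
    \frac c2\diam K_n^*\leq\frac12W(K_n^*)\leq N_n\sup\rho_{K_n^*}
    \leq C_dN_n\sqrt{\diam K_n^*}.
  \end{equation}
  As $N_n\leq N_0$, the diameters of $K_n^*$ are bounded. The sequence
  $K_n^*$ is thus relatively compact, and its limit points have
  inradius one and centroid at the origin. As $\diam K_n^*\geq2$, the
  numbers $N_n$ are bounded away from zero. Then \eqref{eq:decrease}
  forces $D(K_n)\to0$. By Lemma~\ref{lemma:limit}, all limit points
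  are ellipsoids.

  \smallskip
  \noindent
  \textsl{Uniqueness of the limit.} Apply a linear map to $K$ so that
  one of the limit points becomes the unit ball. In case ii), the
  linear parts of the reflections preserve this ball, so they are
  again orthogonal. All of the above therefore applies in the new
  position.

  If $B(0,1-\eps)\subset L\subset B(0,1+\eps)$, then
  \begin{displaymath}
    f_L(y)\leq\sqrt{(1+\eps)^2-\|y\|^2}
    \leq\sqrt{\big((1-\eps)^2-\|y\|^2\big)_+}+2\sqrt\eps
    \leq\rho_L(y)+2\sqrt\eps.
  \end{displaymath}
  For each $\eps\in(0,1)$, this applies to some $L=K_n^*$ and gives
  $N_n\leq1+2\kappa\sqrt\eps$. Since $N_n$ is nonincreasing,
  $\lim N_n\leq1$.

  Let the ellipsoid $E$ be any limit point. The functional
  $L\mapsto\sup\rho_L$ is monotone, homogeneous and translation
  invariant, and so is continuous on convex bodies. Hence
  \eqref{eq:width} yields $W(E)/2\leq\sup\rho_E$. The longest chord of
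  $E$ in each direction is centred at the origin. Thus
  $\sup\rho_E=\rho_E(0)$, which is the geometric mean of the radial
  function of $E$.

  On the other hand, $W(E)/2$ is the largest semiaxis of $E$. This is
  clear in case i). In case ii), the vectors from $S$ are eigenvectors
  of the matrix of $E$ and span $\R^d$, so one of them is the
  direction of a longest axis. The maximum of the radial function of
  $E$ is therefore at most its geometric mean, and $E$ is the unit
  ball.
\end{proof}

\begin{corollary}
  \label{cor:affine}
  Under the conditions of Theorem~\ref{thr:main}, $\vE^m(K)$ is an
  affine image of $K$ for some $m\geq1$ if and only if $K$ is an
  ellipsoid.
\end{corollary}
\begin{proof}
  If $\vE^m(K)$ is an affine image of $K$, then so are the bodies
  $(\vE^{jm}(K))^*$, $j\geq1$. The corresponding affine maps form a
  bounded sequence, so the limiting ellipsoid is also an affine image
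  of $K$. The converse follows from affine equivariance.
\end{proof}

\subsection{Bodies with one reflection}

For the homothety problem, a single reflection suffices, whatever the
regular expectation.

\begin{theorem}
  \label{thr:mirror}
  Let $\ve$ be a regular sublinear expectation, and let $K$ be
  invariant under a reflection. If $\vE^m(K)$ is homothetic to $K$ for
  some $m\geq1$, then $K$ is an ellipsoid.
\end{theorem}
\begin{proof}
  Assume that the reflection is orthogonal, with direction
  $v\in\Sphere$. Let $K_n=\vE^n(K)$ and $N_n=N_{K_n}(\rho_{K_n,v})$.
  These numbers are positive by \eqref{eq:sup}. They satisfy
  \eqref{eq:decrease} by Proposition~\ref{prop:chord} and
  Lemma~\ref{lemma:contraction}. The homothety implies that $N_m=N_0$.
  Hence $D(K)=0$, and Lemma~\ref{lemma:limit} applies.
\end{proof}

\begin{remark}
  Theorem~\ref{thr:mirror} does not extend to quantiles, which fail to
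  be subadditive. The non-elliptic planar bodies from \cite{anrsy25}
  are homothetic to their floating bodies and have several axes of
  symmetry.
\end{remark}

\section{Applications}
\label{sec:applications}

\subsection{Expected random polytopes}

Let $\xi_1,\xi_2,\dots$ be independent copies of $\xi$. The selection
expectation
\begin{displaymath}
  P_m(K)=\E\co\{\xi_1,\dots,\xi_m\}
\end{displaymath}
is the convex body with support function
$\E\max_{i\leq m}\langle\xi_i,u\rangle$, see \cite{vit87}.

\begin{corollary}
  Let $m\geq2$. For every convex body $K$, the normalised iterates of
  $P_m$ converge to an ellipsoid. The body $P_m(K)$ is an affine image
  of $K$ only if $K$ is an ellipsoid.
\end{corollary}
\begin{proof}
  The expected maximum of $m$ independent copies of $\beta$ is given
  by \eqref{eq:spectral} with
  $\nu(d\alpha)=m(m-1)\alpha(1-\alpha)^{m-2}d\alpha$, see
  \cite[Sec.~2.4]{mt21}. Apply Theorem~\ref{thr:main} and
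  Corollary~\ref{cor:affine}.
\end{proof}

Mixtures of spectral expectations are spectral. The same conclusion
therefore holds for an independent random number of points that
exceeds one with positive probability, for instance the geometric
number used in \cite[Sec.~7.2]{mm21}.

\subsection{Depth-trimmed regions}

Spectral expectations generate the weighted-mean trimmed regions of
\cite{dm11}. By Corollary~\ref{cor:affine}, if a single such region of
the uniform distribution on $K$ is affinely equivalent to $K$, then
this distribution is elliptical. By Theorem~\ref{thr:main}, repeated
trimming turns every convex body into an ellipsoid in the limit.

\begin{example}[Zonoid trimming]
  For $\ve=\ve_\alpha$ with $\alpha\in(0,1)$, the set $\vE(K)$ is the
  zonoid-trimmed region, also known as the Ulam floating body
  \cite{hsw19}. Its boundary consists of the centroids of the caps
  that contain the fraction $\alpha$ of the volume of $K$. The
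  normalised iterates converge to an ellipsoid for each $\alpha$ and
  each $K$.
\end{example}

\begin{example}[Cram\'er transform]
  The expectation from Example~\ref{ex:entropic} yields the level set
  \begin{displaymath}
    \vE(K)=\Big\{x:\;\sup_{u\in\R^d}\big(\langle x,u\rangle
    -\log\E e^{\langle\xi,u\rangle}\big)\leq a\Big\}
  \end{displaymath}
  of the large deviation rate function of $\xi$. If this set is
  affinely equivalent to $K$ for one $a>0$, then $K$ is an ellipsoid.
\end{example}

\subsection{Centroid bodies}

For $p\in[1,\infty)$, the $L^p$-centroid body $\Gamma_pK$ has support
function $\|\langle\xi,u\rangle\|_p$. The functional
\begin{equation}
  \label{eq:moment}
  \ve(\beta)=\E\beta+\|(\beta-\E\beta)_+\|_p
\end{equation}
is a regular sublinear expectation, see \cite[Sec.~2.3]{mt21}. It
satisfies $\vE(K)=2^{-1/p}\Gamma_pK$ whenever $K=-K$.

\begin{corollary}
  Let $p\in[1,\infty)$.
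  \begin{enumerate}[i)]
  \item If $K$ is invariant under a reflection and $\Gamma_pK$ is a
    dilate of $K$, then $K$ is an ellipsoid.
  \item If $K$ is unconditional, or if $p\leq2$ and $K$ is arbitrary,
    then $(\Gamma_p^nK)^*$ converges to an ellipsoid.
  \end{enumerate}
\end{corollary}
\begin{proof}
  Since $\Gamma_pK$ is origin symmetric, we may assume that $K=-K$.
  Part i) and the unconditional case follow from
  Theorems~\ref{thr:mirror} and~\ref{thr:main}. The body $\Gamma_2K$
  is always an ellipsoid, and $\Gamma_1K$ is the transform of $K$
  generated by the admissible expectation $\ve_{1/2}$.

  Let $1<p<2$. Admissibility enters the proof of
  Theorem~\ref{thr:main} only through the concavity of \eqref{eq:H}
  for the iterates of $K$. It thus suffices to verify this concavity
  for \eqref{eq:moment} and origin symmetric $K$. In this case,
  $\beta_u=\langle\eta_{\sigma_K},\hat u\rangle$ has a symmetric
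  distribution. For $a>0$, let $\phi_a$ be the even function with
  $\phi_a(0)=0$ and $\phi_a''(t)=e^{-t^2/a^2}$. Then
  $\varphi(t)=t+\phi_a(t)$ belongs to $\Phi$, and
  $\oce_\varphi(\beta_u)=\E\phi_a(\beta_u)$ by symmetry. This function
  of $u$ is concave by Lemma~\ref{lemma:concave}. By scaling, the
  convergent integral $\int_0^\infty\phi_a(t)a^{p-3}\,da$ is a
  positive multiple of $|t|^p$. Hence $\E|\beta_u|^p$ is concave in
  $u$, and so is $\ve(\beta_u)=2^{-1/p}\|\beta_u\|_p$.
\end{proof}

For $p>2$, this argument does not give the concavity of \eqref{eq:H}.
We do not know whether the reflection can then be omitted from
part~i).

\begin{thebibliography}{99}

\bibitem{ahm12}
A.~Ahmadi-Javid. Entropic value-at-risk: a new coherent risk measure.
\emph{J. Optim. Theory Appl.}, 155:1105--1123, 2012.

\bibitem{anrsy25}
M.~A. Alfonseca, F.~Nazarov, D.~Ryabogin, A.~Stancu, and V.~Yaskin.
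Two results on the homothety conjecture for convex bodies of flotation
on the plane. Preprint, 2025.

\bibitem{and96}
B.~Andrews. Contraction of convex hypersurfaces by their affine normal.
\emph{J. Differential Geom.}, 43:207--230, 1996.

\bibitem{and12}
B.~Andrews. Noncollapsing in mean-convex mean curvature flow.
\emph{Geom. Topol.}, 16:1413--1418, 2012.

\bibitem{bt07}
A.~Ben-Tal and M.~Teboulle. An old-new concept of convex risk measures:
the optimized certainty equivalent. \emph{Math. Finance}, 17:449--476,
2007.

\bibitem{bl00}
S.~G. Bobkov and M.~Ledoux. From Brunn--Minkowski to Brascamp--Lieb and
to logarithmic Sobolev inequalities. \emph{Geom. Funct. Anal.},
10:1028--1052, 2000.

\bibitem{bri65}
F.~Brickell. A new proof of Deicke's theorem on homogeneous functions.
\emph{Proc. Amer. Math. Soc.}, 16:190--191, 1965.

\bibitem{cg02}
S.~Campi and P.~Gronchi. The $L^p$-Busemann--Petty centroid inequality.
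\emph{Adv. Math.}, 167:128--141, 2002.

\bibitem{dw26}
J.~Dai and T.~Wang. A positive solution to the $L^p$ projection
centroid conjecture. arXiv:2605.20840, 2026.

\bibitem{dm11}
R.~Dyckerhoff and K.~Mosler. Weighted-mean trimming of multivariate
data. \emph{J. Multivariate Anal.}, 102:405--421, 2011.

\bibitem{fs04}
H.~F\"ollmer and A.~Schied. \emph{Stochastic Finance}. De Gruyter,
Berlin, 2nd edition, 2004.

\bibitem{gar26}
R.~J. Gardner. Shadow systems and $L^p$-centroid bodies.
arXiv:2612.18950, 2026.

\bibitem{hsw19}
H.~Huang, B.~A. Slomka, and E.~M. Werner. Ulam floating bodies.
\emph{J. Lond. Math. Soc.}, 100:425--446, 2019.

\bibitem{jst06}
E.~Jouini, W.~Schachermayer, and N.~Touzi. Law invariant risk measures
have the Fatou property. \emph{Adv. Math. Econ.}, 9:49--71, 2006.

\bibitem{kro07}
P.~A. Krokhmal. Higher moment coherent risk measures.
\emph{Quant. Finance}, 7:373--387, 2007.

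\bibitem{kus01}
S.~Kusuoka. On law invariant coherent risk measures.
\emph{Adv. Math. Econ.}, 3:83--95, 2001.

\bibitem{lx26}
Y.~Lin and S.~Xing. Fixed point rigidity of the operator
$\Gamma_p\Pi_p^*$ and the LYZ conjecture. arXiv:2605.25666, 2026.

\bibitem{msy24}
E.~Milman, S.~Shabelman, and A.~Yehudayoff. Fixed and periodic points
of the intersection body operator. arXiv:2408.08171, 2024.

\bibitem{mm21}
I.~Molchanov and A.~M\"uhlemann. Nonlinear expectations of random sets.
\emph{Finance Stoch.}, 25:5--41, 2021.

\bibitem{mt21}
I.~Molchanov and R.~Turin. Convex bodies generated by sublinear
expectations of random vectors. \emph{Adv. in Appl. Math.}, 131, 2021.
arXiv:2006.02186.

\bibitem{ngu14}
V.~H. Nguyen. Dimensional variance inequalities of Brascamp--Lieb type
and a local approach to dimensional Pr\'ekopa's theorem.
\emph{J. Funct. Anal.}, 266:931--955, 2014.

\bibitem{pre73}
A.~Pr\'ekopa. On logarithmic concave measures and functions.
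\emph{Acta Sci. Math. (Szeged)}, 34:335--343, 1973.

\bibitem{reu23}
C.~Reuter. Local fixed point results for centroid body operators.
arXiv:2312.10574, 2023.

\bibitem{sw94}
C.~Sch\"utt and E.~Werner. Homothetic floating bodies.
\emph{Geom. Dedicata}, 49:335--348, 1994.

\bibitem{sta26}
A.~Stancu. The homothety conjecture for centrally symmetric planar
convex bodies and bodies of revolution. arXiv:2612.31613, 2026.

\bibitem{vit87}
R.~A. Vitale. Expected convex hulls, order statistics, and Banach space
probabilities. \emph{Acta Appl. Math.}, 9:97--102, 1987.

\bibitem{zaw25}
B.~Zawalski. On the homothety conjecture for the body of flotation and
the body of buoyancy on a plane. arXiv:2507.11850, 2025.

\end{thebibliography}

\end{document}
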